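# Quantum diffusion and delocalization in the Anderson model up to stretched-exponential scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Anderson model on $\mathbb Z^d$, $d\ge2$, at small disorder $\lambda$. The single-site law is arbitrary with exponential tails. We prove a central limit theorem for the position of the particle, with the Boltzmann diffusion constant, for $\lambda^{-2}\ll t\le\exp(\lambda^{-1/100})$. Earlier results reached $t=\lambda^{-2-\kappa}$ with a small fixed $\kappa$. We also prove the Drude formula on these scales, and complete delocalization of all bulk eigenvectors on tori of side up to $\exp(\lambda^{-1/100})$. In particular, the two-dimensional localization length is at least stretched-exponential in $1/\lambda$.

## 1. Introduction

Let $H=\Delta+\lambda v$ on $\ell^2(\mathbb Z^d)$, $d\ge2$, where $\Delta$ is the adjacency operator and the $v_x$ are i.i.d. with
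$$\mathbb Ev_x=0,\qquad \mathbb Ev_x^2=1,\qquad \mathbb Ee^{c|v_x|}<\infty\ \text{ for some }c>0 .$$
This includes the Bernoulli, uniform and Gaussian laws.

### Previous results

On the kinetic time scale $\lambda^{-2}$, waves in a weakly random medium obey a linear Boltzmann equation [EY, C, LS]. The proofs rest on a *crossing estimate* for the free resolvent. Lukkarinen [L] characterized, under a regularity assumption, the analytic dispersion relations that satisfy it. The question behind this program is how long the suppression of crossings, and with it classical transport, persists. To my knowledge the best results are the following.

* Erdős, Salmhofer and Yau [ESY] derived the heat equation for the averaged Wigner function on $\mathbb Z^3$ up to time about $\lambda^{-2-1/9800}$.
* Black, Drogin and Hernández [BDH] proved time-averaged diffusive bounds for Gaussian potentials up to time about $\lambda^{-2-\kappa_d}$. Here $\kappa_2=2/13$, $\kappa_3=2/9$, and $\kappa_d=1/2$ for $d>12$. Improving on [SSW, C], they showed that most eigenfunctions have localization length at least about $\lambda^{-2-\kappa_d/2}$. Fu [F] extended this to block models.
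* For the uniform law, two OpenAI preprints give an interval of absolutely continuous spectrum at weak disorder for $d\ge3$ [O1], and pure point spectrum for $d=2$ [O2]. The first explicitly leaves diffusion open.
* Diffusion and delocalization on much longer scales are known for random band matrices [YY, DYYY, LY], which have many independent entries per row.

### New results

Let $\omega(p)=2\sum_j\cos p_j$, and let $dp$ be the normalized measure on $(\mathbb R/2\pi\mathbb Z)^d$. The set of bulk energies is
$$\mathcal E=(-2d,2d)\setminus\big(\{0\}\cup(2d+4\mathbb Z)\big).$$
For $E\in\mathcal E$ let $\varrho_E=\delta(\omega(p)-E)\,dp$. Write $\rho(E)$ for its mass and $\langle\cdot\rangle_E$ for the normalized average. Put
$$D(E)=\frac{\langle|\nabla\omega|^2\rangle_E}{2\pi d\,\rho(E)},\qquad R=\exp(\lambda^{-1/100}).$$
Throughout, $I$ is an arbitrary compact subset of $\mathcal E$.

**Theorem 1 (quantum diffusion).** *Let $t=t(\lambda)$ satisfy $\lambda^2t\to\infty$ and $t\le R$. For every bounded continuous $f$, as $\lambda\to0$,*
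$$\sum_x f\Big(\frac{\lambda x}{\sqrt t}\Big)\,\big|(e^{-itH}\delta_0)(x)\big|^2\longrightarrow\int \mathbb E f\big(\sqrt{2D(E)}\,Z\big)\,\rho(E)\,dE$$
*in probability, where $Z$ is a standard Gaussian vector in $\mathbb R^d$.*

The left side involves no average over time or disorder.

**Theorem 2 (Drude formula).** *As $\lambda\to0$, uniformly in $E\in I$ and $R^{-1}\le\eta\le\lambda^2$,*
$$\eta^2\sum_x|x|^2\,\mathbb E\big|(H-E-i\eta)^{-1}_{0x}\big|^2=(1+o(1))\,\frac{\pi\rho(E)\,\langle|\nabla\omega|^2\rangle_E}{2\,(\eta+\pi\rho(E)\lambda^2)} .$$

**Theorem 3 (delocalization).** *Fix $b>0$ and let $\lambda$ be small enough.*

*(a) Consider $H$ on $(\mathbb Z/L\mathbb Z)^d$ with $\lambda^{-3}\le L\le R$. With probability at least $1-L^{-b}$, every normalized eigenvector with eigenvalue in $I$ satisfies*
$$\|\psi\|_\infty^2\le(\log L)^{82}L^{-d}.$$

*(b) On $\mathbb Z^d$, with probability at least $1-R^{-1}$, every normalized $\ell^2$ eigenfunction with eigenvalue in $I$ satisfies $\sum_{|x|\le R}|\psi(x)|^2\le R^{-1}$.*

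For $d=2$ the predicted localization length is $\exp(c\lambda^{-2})$. So the scale $R$ has the expected form, although the exponent $1/100$ is not optimal. I do not prove diffusion as $t\to\infty$ at fixed $\lambda$ for $d\ge3$. Unlike [ESY], Theorem 1 treats only the position distribution and the initial state $\delta_0$.

### Method and credit

We replace the potential by its complex self-energy and restore the true values one site at a time, in random order. The Ward identity turns the numbers $|G_{xy}|^2$ into the conductances of an electrical network. Restoring a site is, up to a small error, the elimination of one node, and elimination preserves effective resistances. Small resistances give a Nash inequality, which keeps the crossing quantity $\sum_y|G_{xy}|^4$ small. That quantity in turn controls the errors.

Reading the crossing estimate as an $\ell^4$ bound on the full resolvent is due to [BDH]. Trading damping for randomness is the idea of the flow method used in [YY]. The preprint [O1] also reveals the potential in random order. It monitors the same three objects as we do: fourth moments of rows, the entrywise square of the resolvent, and the inverse of the Ward Laplacian under Schur complements. I claim no priority for that framework, and no result of [O1] is used.

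Three features are different here.

1. Whole sites are revealed, rather than binary digits of a uniform variable, so the damped set becomes sparse. This works for any law and ends exactly at the true resolvent.
2. The self-energy is never readjusted. An approximately conserved vector controls the diagonal of the resolvent instead.
3. All resistances are compared with an explicit network up to a factor $1+o(1)$. This identifies the diffusion constant, and the argument covers $d=2$.

## 2. A propagation theorem

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ and $N=L^d$. Let $H_0$ be any real symmetric translation-invariant matrix on $\Lambda$. Let $\nu>0$ and $z=E+i\eta$ with $\eta>0$. Suppose that $w$, with $\operatorname{Im}w>0$, solves
$$w=z+\nu m,\qquad\text{where } M=(H_0-w)^{-1},\quad m=M_{00}. \tag{1}$$
Put $\mu=\operatorname{Im}m$, $\sigma=\eta/\mu$ and $s_0=\sigma+\nu=\operatorname{Im}w/\mu$. The Ward identity gives $s_0\sum_x|M_{0x}|^2=1$. For $q$ in the dual group of $\Lambda$ define
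$$h(q)=s_0\sum_x|M_{0x}|^2(1-\cos q\cdot x),\qquad \ell(q)=\frac{s_0h(q)}{\sigma+\nu h(q)} .$$
Both take values in $[0,2]$. We identify functions of $q$ with Fourier multipliers.

**Theorem 4.** *For every $C_0$ there is $K_0$ with the following property. Let $K\ge\max(K_0,\log N)$, $\varepsilon=K^{-16}$ and $\beta=\varepsilon^5$. Assume:*

* **(H0)** *$\max|M_{xy}|\le C_0$, $\ \mu\ge1/C_0$, and $\sigma N\ge1/\beta$.*
* **(H1)** *$\nu\sum_x|M_{0x}|^4\le\beta$.*
* **(H2)** *The matrix with entries $\nu(M_{xy})^2$ has norm at most $1/5$.*
* **(H3)** *$h(q)>0$ for $q\neq0$, and $\sum_{q\ne0,\ h(q)<9/10}1/h(q)\le\beta s_0N$.*
* **(H4)** *The $U_x$ are real and i.i.d., with $|U_x|\le\beta$, $\ |\mathbb EU_x|\le\beta\nu$, and $|\mathbb EU_x^2-\nu|\le\beta\nu$.*

*Then with probability at least $1-e^{-2K}$, the matrix $G=(H_0+U-z)^{-1}$ satisfies*
$$\max_{x,y}|G_{xy}-M_{xy}|\le\varepsilon \tag{2}$$
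*and, simultaneously for all $f\in\mathbb C^\Lambda$,*
$$\Big|\frac\sigma2\sum_{x,y}|G_{xy}|^2|f_x-f_y|^2-\langle f,\ell f\rangle\Big|\le2\varepsilon^{1/2}\langle f,\ell f\rangle. \tag{3}$$

Hypothesis (H1) is the crossing estimate. Hypothesis (H3) says that the classical resistance of the sample is small.

## 3. Proof of Theorem 4

Constants depend only on $C_0$. Note that $\nu\le2\beta^2$ and $\varepsilon^{1/4}=K^{-4}$.

### 3.1 The process

For $A\subset\Lambda$ let
$$G=(H_0+U1_{\Lambda\setminus A}-\nu m1_A-z)^{-1}.$$
This complex symmetric matrix equals $M$ for $A=\Lambda$, and it is the true resolvent for $A=\emptyset$.

Start with $A_0=\Lambda$. At each step remove a uniformly chosen site $a$ from $A=A_n$ and reveal $U_a$. Let $\mathcal F_n$ be the resulting filtration. Primes denote the state after the step. The rank-one formula gives
$$G'_{xy}=G_{xy}-\tau G_{xa}G_{ay},\qquad \tau=\frac{U_a+\nu m}{1+(U_a+\nu m)G_{aa}} . \tag{4}$$

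Let $X=\Lambda\sqcup A$. Every site has a permanent *node* of weight $s=\sigma$, and every site of $A$ has a second node of weight $s=\nu$. We identify $A$ with the set of second nodes, and we extend functions on $A$ by zero to $X$. We view $G$ as a kernel on $X\times X$ by evaluating it at the underlying sites. Its rows are denoted $G_x$.

We write $\|\cdot\|_p$ for the norm of $L^p(X,s)$. The notations $|f|$ and $\langle f,g\rangle$, and the matrix norm $\|\cdot\|$, are unweighted.

Set $\mathcal Gf(x)=\sum_{y\in X}G_{xy}f_ys_y$. The Ward identity $\operatorname{Im}G=\mu\,G(\sigma+\nu1_A)G^*$ reads $\operatorname{Im}\mathcal G=\mu\,\mathcal G\mathcal G^*$ on $L^2(X,s)$. Hence
$$\|G_x\|_2^2=\operatorname{Im}G_{xx}/\mu,\qquad \|\mathcal Gf\|_2\le\mu^{-1}\|f\|_2 . \tag{5}$$

We monitor the following objects.

**Crossings.** Put $\phi_x=\nu\sum_{y\in A}|G_{xy}|^4$.

**The network.** Put $c_{xy}=s_xs_y|G_{xy}|^2$ and $(\mathcal Lf)_x=\sum_{y\in X}c_{xy}(f_x-f_y)$. Call a real function $g$ on $X$ *neutral* if $\sum_xg_x=0$. For such $g$ let
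$$\mathcal R(g)=\langle g,\mathcal L^{-1}g\rangle=\sup_f\big(2\langle f,g\rangle-\langle f,\mathcal Lf\rangle\big).$$

The initial form $\mathcal R_0$ is explicit. Let $g^\flat$ be the function on $\Lambda$ obtained by summing $g$ over the nodes at each site, and put $\hat g(q)=\sum_xg_x^\flat e^{-iq\cdot x}$. The matrix $(|M_{xy}|^2)$ is the multiplier $(1-h)/s_0$. Substitution then shows that $f=g/s+\frac{1-h}{s_0h}g^\flat$ solves $\mathcal L_0f=g$, where the second term is evaluated at the underlying site. So the initial network is connected, and
$$\mathcal R_0(g)=\sum_x\frac{g_x^2}{s_x}+\frac1N\sum_{q\neq0}\frac{1-h(q)}{s_0h(q)}\,|\hat g(q)|^2 . \tag{6}$$

**The diagonal.** For $x,y\in A$ put
$$B_{xy}=\nu(G_{xy})^2,\qquad Q=(1-B)^{-1},\qquad\theta_x=G_{xx}-m,\qquad\chi=Q\theta .$$

A state is *good* if the following hold.

* **(G1)** $\max|G_{xy}-M_{xy}|\le\varepsilon$.
* **(G2)** $\max_x\phi_x\le\varepsilon^3$.
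* **(G3)** The network is connected, and $|\mathcal R(g)-\mathcal R_0(g)|\le\varepsilon^{1/2}\mathcal R_0(g)$ for all neutral $g$ on $X\subset X_0$.
* **(G4)** $\|B\|\le1/2$.
* **(G5)** $\|\chi\|_\infty\le\varepsilon^{5/4}$.

The initial state is good.

### 3.2 Properties of good states

Let $G^\circ_{xy}=G_{xy}1(x,y\in A,\ x\ne y)$, and let $\mathcal G^\circ$ be the corresponding operator on $L^2(X,s)$. Row sums of matrices always mean sums of absolute values.

**Lemma 5.** *In a good state, $|G_{xy}|\le C$ and $\|G_x\|_2^2=1+O(\varepsilon)$. Moreover:*

*(a) $\nu\sum_{a\in A}|G_{xa}|^2|\mathcal Gf(a)|^2\le C\varepsilon^{3/2}\|f\|_2^2$ for all $x$ and $f$. The same holds for $\mathcal G^\circ$.*

*(b) The row sums of $Q$ are at most $CK$, and $|\theta_a|\le3\varepsilon^{5/4}$ for $a\in A$.*

*(c) If $sf$ is neutral, then $\mathcal R(sf)\le\frac98\|f\|_2^2+2\beta\|f\|_1^2$.*

*(d) (Nash inequality.) For real $f$, $\ \sum_{x,y}c_{xy}f_xf_y\le\frac16\|f\|_2^2+9\beta\|f\|_1^2$.*

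*Proof.* The first two claims follow from (G1) and (5).

(a) By Cauchy–Schwarz the sum is at most $\phi_x^{1/2}\|\mathcal Gf\|_\infty\|\mathcal Gf\|_2$. Both norms are at most $C\|f\|_2$. The operator $\mathcal G^\circ$ is a compression of $\mathcal G$ minus a diagonal of size $O(\nu)$, so it obeys the same bounds.

(b) The row sums of $B$ are at most $1+C\varepsilon$. Those of $B^k$ are therefore at most $\min\{(1+C\varepsilon)^k,\sqrt N\,2^{-k}\}$. Sum over $k$, using the first bound for $k\le K$ and the second for $k>K$. Finally, $\theta=(1-B)\chi$.

(c) Put $g=sf$ in (6). The modes with $h\ge9/10$ contribute at most $|g^\flat|^2/(9s_0)\le\|f\|_2^2/9$. By (H3) the others contribute at most $\beta\|f\|_1^2$. Now use (G3).

(d) Let $f_0$ be $f$ minus its $s$-average. Then $\|f_0\|_1\le2\|f\|_1$. Since $\sum s_x\ge1/\beta$, also $\|f_0\|_2^2\ge\|f\|_2^2-\beta\|f\|_1^2$. By (c),
$$\langle f,\mathcal Lf\rangle\ge2\langle f,sf_0\rangle-\mathcal R(sf_0)\ge\tfrac78\|f\|_2^2-9\beta\|f\|_1^2 .$$
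Combine this with $\sum c_{xy}f_xf_y\le(1+C\varepsilon)\|f\|_2^2-\langle f,\mathcal Lf\rangle$. ∎

In the rest of this section, $\mathbb E$ without conditioning is the expectation over $U_a$ alone. Put $\zeta=|\tau|+\sqrt\nu$ and $\tilde\theta_a=-\mathbb E\tau/\nu$. In a good state, expanding (4) and using (H4) gives
$$\begin{gathered}\zeta\le C\beta,\qquad\mathbb E\zeta^2\le C\nu,\qquad\tilde\theta_a=\theta_a+O(\beta)=O(\varepsilon^{5/4}),\\ \mathbb E\tau^2=\nu(1+O(\beta)),\qquad\mathbb E|\tau|^2=\nu(1+O(\beta)).\end{gathered} \tag{7}$$

### 3.3 Summing increments

Let $\xi$ be a square matrix or a scalar that depends on $\mathcal F_n$, $a$ and $U_a$. Write
$$\mathbb S\xi=\sum_{a\in A}\mathbb E\xi=|A|\;\mathbb E[\xi\mid\mathcal F_n].$$
Define the *size* of $\xi$ by
$$[\xi]=\max\Big\{\sup_{a,U_a}\|\xi\|,\ \|\mathbb S\xi\|,\ \|\mathbb S\,\xi^*\xi\|^{1/2},\ \|\mathbb S\,\xi\xi^*\|^{1/2}\Big\}.$$
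Size is a norm, and $[P_1\xi P_2]\le\|P_1\|\,[\xi]\,\|P_2\|$ for $\mathcal F_n$-measurable $P_1,P_2$. Also
$$[(1+\xi)^{-1}-1]\le2[\xi]\qquad\text{if }[\xi]\le\tfrac12 . \tag{8}$$
Indeed, the matrix on the left equals both $-(1+\xi)^{-1}\xi$ and $-\xi(1+\xi)^{-1}$, which handles three of the four terms. For the mean, write it as $-\xi+\xi(1+\xi)^{-1}\xi$ and use Cauchy–Schwarz.

**Lemma 6.** *Let $\xi_n$, $0\le n<N$, have a fixed dimension at most $2N$, and suppose $[\xi_n]\le b$ for a deterministic $b$. With probability at least $1-e^{-10K}$, all partial sums have norm at most $CKb$. For real scalars, the partial sums are still bounded above by $CKb$ if the requirement $|\mathbb S\xi_n|\le b$ is weakened to $\mathbb S\xi_n\le b$.*

*Proof.* We have $\sum_n1/|A_n|\le2K$. So the conditional means add up to at most $2Kb$. The centered sums form a martingale with increments at most $2b$ and both predictable quadratic variations at most $2Kb^2$.

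The matrix Freedman inequality [T, Corollary 1.3] states that a $k\times k$ martingale with increments at most $b_0$ and both variations at most $V$ ever reaches norm $r$ with probability at most
$$2k\exp\Big(-\frac{r^2/2}{V+b_0r/3}\Big).$$
Take $r=CKb$. ∎

Let $n_*$ be the first time at which the state is not good, and put $n_*=N$ if there is none. All increments below start from a good state, and we set them to zero for $n\ge n_*$.

We will apply Lemma 6 at most $N^2+2N+2$ times, so the exceptional events have total probability at most $e^{-2K}$. Outside them we show that the state at time $n_*$ is good. It follows that $n_*=N$ and that the final state is good.

### 3.4 Condition (G1)

By (7) and (G2), the increment $-\tau G_{xa}G_{ay}$ has size at most $C\varepsilon^{5/4}$. So at time $n_*$ we have $|G_{xy}-M_{xy}|\le CK\varepsilon^{5/4}\le\varepsilon$.

### 3.5 Condition (G2)

Fix $x$. For $y\in A$ put $f_y=|G_{xy}|^2$ and $u_y=f_y\overline{G_{xy}}$. Then $\|f\|_2^2=\phi_x$ and $\|f\|_1\le2$.

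We also have $\|u\|_2^2\le C\varepsilon^5$. Indeed, where $|G_{xy}|\le2\varepsilon$ we use (G2). Elsewhere $|G_{xy}|\le2|M_{xy}|$, and we use (H1).

Apply the inequality
$$|g+k|^4\le|g|^4+4|g|^2\operatorname{Re}(\bar gk)+6|g|^2|k|^2+4|g||k|^3+|k|^4$$
to (4), and account for the loss of the term $y=a$. This gives $\phi_x'-\phi_x\le\xi^{(1)}+\xi^{(2)}$, where
$$\xi^{(1)}=-4\operatorname{Re}\big(\tau G_{xa}\,\mathcal Gu(a)\big),$$
$$\xi^{(2)}=|\tau|^2f_a\Big(\frac6\nu\sum_yc_{ay}f_y+C\beta\Big)-(1-C\beta)\,\nu f_a^2 .$$

By (5), (7) and Lemma 5(a),
$$[\xi^{(1)}]\le C\beta+C\varepsilon^{3/4}\|u\|_2\le C\varepsilon^{13/4}.$$
Since $|\xi^{(2)}|\le C\zeta^2f_a$, both $\sup|\xi^{(2)}|$ and $\mathbb S|\xi^{(2)}|^2$ are $O(\beta^2)$. By the Nash inequality,
$$\mathbb S\xi^{(2)}\le6\sum_{a,y}c_{ay}f_af_y-\|f\|_2^2+C\beta\le C\beta .$$
The one-sided form of Lemma 6 gives $\phi_x\le\beta+CK\varepsilon^{13/4}\le\varepsilon^3$ at time $n_*$.

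### 3.6 Condition (G3)

By (4), for $x,y\in X'=X\setminus\{a\}$,
$$c'_{xy}=c_{xy}+p_{xy}+\frac{|\tau|^2}{\nu^2}c_{xa}c_{ay},\qquad p_{xy}=-2s_xs_y\operatorname{Re}\big(\tau\overline{G_{xy}}G_{xa}G_{ay}\big).$$
Let $\mathcal P$ be the Laplacian on all of $X$ with signed conductances $p_{xy}$. Put $c_a=\sum_{y\ne a}c_{ay}=\nu(1+O(\varepsilon))$. Let $\mathcal K$ be the Laplacian with conductances $c_{xa}c_{ay}/c_a$ for $x,y\neq a$. Define
$$\tilde{\mathcal L}=\mathcal L+\mathcal P+\gamma\mathcal K,\qquad\gamma=\frac{|\tau|^2c_a}{\nu^2}-1+2\operatorname{Re}(\tau G_{aa}).$$

The conductances of $\tilde{\mathcal L}$ at $a$ are $(1-2\operatorname{Re}(\tau G_{aa}))\,c_{ay}$. Eliminating $a$ by a Schur complement therefore replaces these edges by $(1-2\operatorname{Re}(\tau G_{aa}))\,\mathcal K$. The result is exactly $\mathcal L'$. So if $\tilde{\mathcal L}$ is positive definite on neutral functions, then the new network is connected and
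$$\mathcal R'(g)=\langle g,\tilde{\mathcal L}^{-1}g\rangle\qquad\text{for neutral $g$ on }X'. \tag{9}$$
We claim that on neutral functions
$$\big[\mathcal L^{-1/2}(\mathcal P+\gamma\mathcal K)\mathcal L^{-1/2}\big]\le C\varepsilon^{3/4}. \tag{10}$$
In particular, $\tilde{\mathcal L}$ is positive definite there.

*The term $\mathcal P$.* For real $f$ put $J_{xy}=(f_x-f_y)G_{xy}$ and $W_{xa}=(\mathcal G\overline{J_x})(a)$. Then
$$\sum_xs_x\|J_x\|_2^2=2\langle f,\mathcal Lf\rangle,\qquad(\mathcal Pf)_x=-2s_x\operatorname{Re}(\tau G_{xa}W_{xa}).$$
Lemma 5(c) and Cauchy–Schwarz give
$$\mathcal R(\mathcal Pf)\le C|\tau|^2\sum_xs_x\big(|G_{xa}|^2+\beta\big)|W_{xa}|^2 .$$
Since $|W_{xa}|\le C\|J_x\|_2$, this is at most $C\beta^2\langle f,\mathcal Lf\rangle$. Summing over $a$ instead, with Lemma 5(a) and (5), gives
$$\mathbb S\,\mathcal R(\mathcal Pf)\le C\varepsilon^{3/2}\langle f,\mathcal Lf\rangle .$$
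For the mean, write $f_x-f_y=(f_x-f_a)+(f_a-f_y)$ and use the symmetry between $x$ and $y$:
$$\langle f,\mathbb S\mathcal Pf\rangle=2\operatorname{Re}\sum_xs_x\sum_{a\in A}\nu\tilde\theta_aJ_{xa}W_{xa}=O(\varepsilon)\langle f,\mathcal Lf\rangle .$$
These three bounds say that $[\mathcal L^{-1/2}\mathcal P\mathcal L^{-1/2}]\le C\varepsilon^{3/4}$.

*The term $\gamma\mathcal K$.* Let $f_*=\sum_{y\neq a}c_{ay}f_y/c_a$. Then $(\mathcal Kf)_y=c_{ay}(f_y-f_*)$ for $y\ne a$, and
$$\langle f,\mathcal Kf\rangle=\sum_{y\ne a}c_{ay}(f_y-f_*)^2\le\sum_yc_{ay}(f_y-f_a)^2 .$$
Since $c_{ay}\le C\nu s_y$ and $c_a\le2\nu$, Lemma 5(c) gives $\mathcal R(\mathcal Kf)\le C\nu\langle f,\mathcal Kf\rangle$. Thus the matrices $Y_a=\mathcal L^{-1/2}\mathcal K\mathcal L^{-1/2}$ satisfy
$$0\le Y_a\le C\nu,\qquad\sum_{a\in A}Y_a\le2 .$$
By (7), $|\gamma|\le C\zeta^2/\nu$, $\ \mathbb E\gamma^2\le C\beta^2/\nu$, and $\mathbb E\gamma=O(\varepsilon)$. Hence $[\gamma Y_a]\le C\varepsilon$. This proves (10).

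Let $\mathcal H$ be the fixed Hilbert space of neutral functions on $X_0$ with squared norm $\mathcal R_0$. Let $\Pi$ be its orthogonal projection onto the functions supported in the current $X$. By (G3), the map $O=\mathcal L^{-1/2}\Pi$ from $\mathcal H$ to $\ell^2(X)$ has norm at most $2$. By (8) and (10), the operator
$$\xi_n=O^*\big(\mathcal L^{1/2}\tilde{\mathcal L}^{-1}\mathcal L^{1/2}-1\big)O$$
on $\mathcal H$ has size at most $C\varepsilon^{3/4}$. For neutral $g$ supported in $X_{n_*}$, (9) telescopes to
$$\mathcal R_{n_*}(g)-\mathcal R_0(g)=\Big\langle g,\sum_{n<n_*}\xi_n\,g\Big\rangle_{\mathcal H}.$$
Lemma 6 now gives (G3), because $CK\varepsilon^{3/4}\le\varepsilon^{1/2}$.

### 3.7 Condition (G4)

All indices here and in Section 3.8 lie in $A$. Put $\tau_2=\tau^2-\nu/(1-B_{aa})$. Since $B_{aa}=O(\nu)$, we have $|\tau_2|\le C\beta\zeta$ and $\mathbb E\tau_2=O(\beta\nu)$. Define the symmetric matrix
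$$F_{xy}=\nu G^\circ_{xa}G^\circ_{ay}\big(-2\tau G_{xy}+\tau_2G_{xa}G_{ay}\big).$$
Its row and column $a$ vanish. By (4),
$$B'_{xy}=B_{xy}+F_{xy}+\frac{B_{xa}B_{ay}}{1-B_{aa}}\qquad(x,y\ne a).$$
So $1-B'$ is a Schur complement of $1-B-F$. Consequently $Q'$ is the restriction of $(1-B-F)^{-1}$ to $A'$.

The row sums of $F$ are $O(\beta)$. Those of
$$\mathbb SF_{xy}=2\nu G_{xy}\,\mathcal G^\circ(\tilde\theta G_x^\circ)(y)+O(\beta)\,\nu^2\sum_a|G_{xa}G_{ay}|^2$$
are $O(\varepsilon)$, by Cauchy–Schwarz and (5). By symmetry the same bounds hold for the operator norms.

Let $B^\circ$ be $B$ without its diagonal. Then
$$(Ff)_x=-2\tau G^\circ_{xa}\,\mathcal G^\circ(G_xf)(a)+\tau_2(G^\circ_{xa})^2(B^\circ f)_a, \tag{11}$$
where $G_xf$ is the pointwise product. Since $\sum_{x\in A}\|G_xf\|_2^2\le2|f|^2$, Lemma 5(a) and (G2) give $\mathbb S|Ff|^2\le C\varepsilon^{3/2}|f|^2$. As $F^*=\bar F$, we conclude that $[F]\le C\varepsilon^{3/4}$.

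By (8) and $\|Q\|\le2$, the increment
$$(1-B-F)^{-1}-Q=\big((1-QF)^{-1}-1\big)Q$$
also has size at most $C\varepsilon^{3/4}$. Extend it by zero to $\Lambda\times\Lambda$. Then $Q_{n_*}$ is a principal submatrix of $Q_0$ plus the sum of the increments. By (H2), $\|Q_0-1\|\le1/4$. Lemma 6 gives $\|Q_{n_*}-1\|\le1/3$, and hence $\|B_{n_*}\|\le1/2$.

### 3.8 Condition (G5)

Put
$$j_x=-\Big(\tau+\frac{\nu\theta_a}{1-B_{aa}}\Big)(G^\circ_{xa})^2 .$$
By (4), $\theta'_x=\theta_x+j_x+B_{xa}\theta_a/(1-B_{aa})$ for $x\ne a$. Let $\tilde\chi$ solve $(1-B-F)\tilde\chi=\theta+j$. Eliminating the variable $a$ shows that $\chi'$ is the restriction of $\tilde\chi$ to $A'$. The increment $\xi=\tilde\chi-\chi$ satisfies
$$\xi=Qr+QF\xi,\qquad r=j+F\chi . \tag{12}$$
By (7) the leading terms in $\mathbb Ej_x$ cancel, so $\mathbb Sj_x=O(\beta)$. Therefore $\|\mathbb Sr\|_\infty\le C\varepsilon^2$.

For a nonnegative kernel $\Gamma$ on $A\times A$, let $\|\Gamma\|_*$ be the largest $\|\cdot\|_2$ norm of a row or column. By (11), $|r_x|\le\zeta\Gamma^0_{xa}$, where
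$$\Gamma^0_{xa}=C|G_{xa}|^2+C|G_{xa}|\,\big|\mathcal G^\circ(G_x\chi)(a)\big| .$$
Since $\mathcal G^\circ(G_x\chi)(a)=\mathcal G(G_a^\circ\chi)(x)$, Lemma 5(a) applies to both rows and columns. Together with (G2) and (G5) it gives $\|\Gamma^0\|_*\le C\varepsilon^{3/2}$.

We majorize the action of $Q$ and $F$ by two operations on kernels:
$$(\mathsf Q\Gamma)_{xa}=\sum_y|Q_{xy}|\Gamma_{ya},\qquad(\mathsf F\Gamma)_{xa}=\nu\sum_y|G_{xa}G_{ay}|\big(|G_{xy}|+|G_{xa}G_{ay}|\big)\Gamma_{ya}.$$
They satisfy
$$\|\mathsf Q\Gamma\|_*\le CK\|\Gamma\|_*,\qquad\|\mathsf F\Gamma\|_*\le C\|\Gamma\|_*,\qquad\nu\sum_a(\mathsf F\Gamma)_{xa}\le C\|\Gamma\|_* . \tag{13}$$

The first bound follows from Lemma 5(b) and the symmetry of $Q$. The second follows from $(\mathsf F\Gamma)_{xa}\le C|G_{xa}|\,\|\Gamma\|_*$. For the third, the kernel $|G_{ay}|\Gamma_{ya}$ has $L^1$ norm at most $C\|\Gamma\|_*$ in each variable. The Schur test then bounds the part containing $|G_{xy}|$. For the other part, sum first over $y$ and then over $a$.

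Iterating (12) gives $|\xi_x|\le\zeta\Gamma^1_{xa}$, where
$$\Gamma^1=\sum_{k\ge0}(C\beta\,\mathsf Q\mathsf F)^k\,\mathsf Q\Gamma^0,\qquad\|\Gamma^1\|_*\le CK\varepsilon^{3/2}.$$
Hence $\mathbb S|\xi_x|^2\le CK^2\varepsilon^3$. By (12) and the third bound in (13),
$$|\mathbb S\xi_x|\le CK\big(\|\mathbb Sr\|_\infty+\|\Gamma^1\|_*\big)\le CK^2\varepsilon^{3/2}.$$
The row-sum bounds on $Q$ and $F$ also give $\|\xi\|_\infty\le CK\|r\|_\infty\le CK\beta$. Thus $[\xi_x]\le CK^2\varepsilon^{3/2}$.

Set $\xi_x=0$ once $x$ has left $A$. Initially $\chi=0$, so Lemma 6 gives $\|\chi_{n_*}\|_\infty\le CK^3\varepsilon^{3/2}\le\varepsilon^{5/4}$.

### 3.9 Conclusion

The final state is good, and (G1) is (2). In this state $X=\Lambda$ and $s\equiv\sigma$. So (6) is the form of the multiplier
$$\frac1\sigma+\frac{1-h}{s_0h}=\frac1{\sigma\ell}.$$
Inverting the form inequalities in (G3) gives (3). ∎

## 4. The free resolvent

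We now verify the hypotheses for $H_0=\Delta$. Let $w=E+i\kappa$ with $E\in I$ and $0<\kappa\le1$. Let $M^\infty=(\Delta-w)^{-1}$ on $\mathbb Z^d$, with symbol $\hat M(p)=(\omega(p)-w)^{-1}$. All estimates are uniform in $E\in I$.

The set $\mathcal E$ contains no critical value of $\omega$. Hence $\kappa|\hat M|^2dp\to\pi\varrho_E$ weakly as $\kappa\to0$, and in particular $\operatorname{Im}M^\infty_{00}\to\pi\rho(E)>0$. For the same reason,
$$\kappa\int_{|\omega-E|>Y\kappa}|\hat M|^2dp\le C/Y . \tag{14}$$

**Lemma 7.** *$|M^\infty_{0x}|\le C$ and $\kappa\sum_x|M_{0x}^\infty|^4\le C\kappa^{2/3}$.*

*Proof.* We first show that the second fundamental form of $\{\omega=E\}$ is nowhere zero. If it vanished at $p$, then with $n_j=\sin p_j$ we would have $\operatorname{diag}(\cos p_j)=nu^{\mathsf T}+un^{\mathsf T}$ for some vector $u$. The diagonal entries force $n_j\ne0$ for all $j$. The off-diagonal entries then give
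$$\frac{\cos p_i}{\sin^2p_i}=-\frac{\cos p_j}{\sin^2p_j}\qquad(i\ne j).$$
Hence $\cos p_i=-\cos p_j$ for all $i\ne j$. This gives $E=0$, which is excluded.

Van der Corput's lemma in local graph coordinates now gives $|\hat\varrho_e(x)|\le C(1+|x|)^{-1/2}$ for $e$ near $I$. Differentiating in the same coordinates gives $|\partial_e\hat\varrho_e(x)|\le C(1+|x|)$. So $e\mapsto\hat\varrho_e(x)$ is Hölder continuous with exponent $1/3$, uniformly in $x$.

In $\partial_wM^\infty_{0x}=\int\hat\varrho_e(x)(e-w)^{-2}de$, subtract $\hat\varrho_E(x)$ on a fixed interval around $E$. This yields $|\partial_wM_{0x}^\infty|\le C\kappa^{-2/3}$. By Plancherel, $\sum_x|\partial_wM^\infty_{0x}|^2\le C\kappa^{-3}$. So the $\ell^4$ norm of $\partial_wM^\infty_{0\,\cdot}$ is at most $C\kappa^{-13/12}$. Integrating from height $\kappa$ to height $1$ proves both claims. ∎

For $q\in[-\pi,\pi]^d$ define
$$h^\infty(q)=\frac{\int|\hat M(p+q)-\hat M(p)|^2dp}{2\int|\hat M(p)|^2dp},\qquad S(q)=\kappa\int\hat M(p)\hat M(p+q)\,dp .$$
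By Plancherel, $h^\infty$ is the infinite-volume version of $h$. Since $\omega$ is even, $S$ is the symbol of the matrix with entries $\kappa(M^\infty_{xy})^2$.

**Lemma 8.** *As $\kappa\to0$ the following hold.*

*(i) Uniformly for $q=\kappa k$ with $k$ in a bounded set,*
$$h^\infty(q)=(1+o(1))\Big\langle\frac{(k\cdot\nabla\omega)^2}{4+(k\cdot\nabla\omega)^2}\Big\rangle_E\asymp|k|^2 .$$

*(ii) If $|q|/\kappa\to\infty$, then $h^\infty(q)\to1$.*

*(iii) $\sup_q|S(q)|\to0$.*

*Proof.* First let $k$ be bounded. Write $\omega(p)=E+\kappa y$ and $\omega(p+q)=\omega(p)+\kappa\alpha$, so that $\alpha=k\cdot\nabla\omega+O(\kappa|k|^2)$. By (14), the region $|y|>Y$ contributes $O(|k|^2/Y)$ to $h^\infty$ and $O(1/Y)$ to $S$. On the rest use $dp=\kappa\,dy\,d\varrho_{E+\kappa y}$, and let first $\kappa\to0$ and then $Y\to\infty$. The identities
$$\int\frac{\alpha^2\,dy}{(1+y^2)(1+(y+\alpha)^2)}=\frac{2\pi\alpha^2}{4+\alpha^2},\qquad\int\frac{dy}{(y-i)(y+\alpha-i)}=0$$
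give (i) with additive error $o(|k|^2)$, and also $S(q)\to0$. By cubic symmetry $\langle(k\cdot\nabla\omega)^2\rangle_E=|k|^2\langle|\nabla\omega|^2\rangle_E/d$, so the error is relatively small.

It remains to show that
$$\kappa\int|\hat M(p)\hat M(p+q)|\,dp\to0\qquad\text{if }|q|/\kappa\to\infty. \tag{15}$$
Pass to a subsequence along which $E\to E_*$ and $(\omega(\cdot+q)-\omega)/|q|$ converges uniformly. The limit has the form
$$g(p)=\sum_j(a_j\cos p_j+b_j\sin p_j)\not\equiv0 .$$

We claim that $g\ne0$ almost everywhere for $\varrho_{E_*}$. Otherwise, by analyticity, $g$ vanishes on an open piece of $\{\omega=E_*\}$. After relabeling, this piece is a graph over $(p_2,\dots,p_d)$. On it
$$\cos p_1=u:=\tfrac12E_*-\sum_{j\ge2}\cos p_j,\qquad-b_1\sin p_1=P:=a_1u+\sum_{j\ge2}(a_j\cos p_j+b_j\sin p_j).$$
Hence $b_1^2(1-u^2)=P^2$ identically in $p_2,\dots,p_d$. Since $\max|u|=|E_*|/2+d-1>1$, we get $b_1=0$ and $P\equiv0$. The mean of $P$ is $a_1E_*/2$, so $a_1=0$. Then $g\equiv0$, a contradiction.

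Fix $\gamma>0$. By Cauchy–Schwarz, the set $\{|g|\le\gamma\}$ contributes at most $C\varrho_{E_*}(|g|\le\gamma)^{1/2}+o(1)$ to (15). On its complement, eventually one of $|\omega(p)-E|$ and $|\omega(p+q)-E|$ exceeds $\gamma|q|/4$. By (14) this part contributes at most $C(\kappa/(\gamma|q|))^{1/2}$. Letting $\gamma\to0$ proves (15). ∎

**Proposition 9.** *Let $\lambda$ be small, $\nu=\lambda^2$ and $H_0=\Delta$ on $\Lambda$. Suppose that*
$$L\ge\lambda^{-3},\qquad\log N\le K\le\lambda^{-1/90},\qquad E\in I,\qquad K^{81}/N\le\eta\le\lambda^2 .$$
*Then (1) has a solution for which $G=(\Delta+\lambda v-z)^{-1}$ on $\Lambda$ satisfies (2) and (3) with probability at least $1-e^{-K}$. Moreover $|M_{xy}|\le C$ and $\mu=\pi\rho(E)+o(1)$. With $\kappa=\eta+\lambda^2\mu$,*
$$\ell(q)=\frac{\kappa h(q)}{\eta+\lambda^2\mu h(q)},\qquad h(q)=(1+o(1))\frac{\langle|\nabla\omega|^2\rangle_E\,|q|^2}{4d\kappa^2}\quad\text{if }|q|=o(\lambda^2). \tag{16}$$

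*Proof.* We use Lemmas 7 and 8 on a slightly larger compact set of energies.

Suppose $\kappa=\operatorname{Im}w\asymp\lambda^2$. A contour shift gives $|M^\infty_{0x}|\le C\kappa^{-1}e^{-c\kappa|x|}$, and $\kappa L\ge cL^{1/3}$. The torus resolvent $M$ is the periodization of $M^\infty$. Identifying $\Lambda$ with a centered cube, the rows $M_{0\,\cdot}$ and $M^\infty_{0\,\cdot}$ therefore differ by at most $L^{-10}$ in $\ell^1$. Since $|q|\ge2\pi/L$ for $q\ne0$, both lemmas hold on the torus as well.

In particular, for suitable $c$ and $C$ the map $w\mapsto z+\nu M_{00}(w)$ preserves the compact convex set $\{|w-z|\le C\nu,\ \operatorname{Im}w\ge c\nu\}$. Brouwer's theorem gives a solution of (1). Lemma 8(i) then gives (16).

We have $\beta=K^{-80}\ge\lambda^{8/9}$, and $K\to\infty$ as $\lambda\to0$. So (H0) and (H1) follow from Lemma 7, and (H2) follows from Lemma 8(iii).

By Lemma 8(i) and (ii), $h(q)<9/10$ implies $|q|\le C\kappa$ and $h(q)\ge c|q|^2/\kappa^2$. Since $d\ge2$,
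$$\frac1{s_0N}\sum_{q\ne0,\ h(q)<9/10}\frac1{h(q)}\le\frac{C\lambda^2}N\sum_{q\ne0}\frac1{|q|^2}\le C\lambda^2\log L\le\beta .$$
This is (H3).

Finally, condition on the event that $|v_x|\le\lambda^{-1/10}$ for all $x\in\Lambda$. Its probability is at least $1-e^{-2K}$. The conditioned variables are still i.i.d., and their first two moments change by $O(\lambda^{10})$. So $U=\lambda v$ satisfies (H4), and Theorem 4 applies. ∎

## 5. Proofs of the main theorems

If $\psi$ is a normalized eigenfunction with eigenvalue within $\eta$ of $E$, then
$$|\psi(x)|^2\le2\eta\operatorname{Im}G_{xx}(E+i\eta). \tag{17}$$

**Proof of Theorem 3(a).** Take $K=(b+2d)\log L$ and $\eta=K^{81}/N$. Apply Proposition 9 on an $\eta$-net of $I$ with at most $N$ points. A union bound, (2) and (17) give the claim. ∎

From now on take $L=\lceil R^{10d}\rceil$ and $K=\lambda^{-1/90}$. Then $e^{-K}$ is smaller than every power of $1/R$. The torus carries the potential of the centered cube in $\mathbb Z^d$.

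Expand $e^{-itH}$ in a Dyson series in $\Delta$. The $n$-th term has norm at most $(2dt)^n/n!$ and moves at most $n$ steps. So for every potential, on $\mathbb Z^d$ and on $\Lambda$, the part of $e^{-itH}\delta_x$ at distance at least $r$ from $x$ has norm at most $e^{6dt-r}$. For $|x|\le R$ the two evolutions differ by at most $2e^{6dt-L/4}$.

Taking Laplace transforms, the corresponding resolvent columns differ by at most $C\eta^{-1}e^{-c\eta L}$. Their tails beyond distance $r$ are at most $C\eta^{-1}e^{-c\eta r}$, so
$$\sum_x|x|^k|G_{0x}|^2\le C\eta^{-2-k}\qquad(k=2,4). \tag{18}$$
We may therefore work on the torus.

**Proof of Theorem 3(b).** Take $\eta=R^{-d-2}$ and an $\eta$-net of $I$. With probability at least $1-R^{-1}$, the infinite-volume resolvent satisfies $\operatorname{Im}G_{xx}\le C$ at all net points and all $|x|\le R$. By (17), $\sum_{|x|\le R}|\psi(x)|^2\le CR^d\eta\le R^{-1}$. ∎

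**Proof of Theorem 2.** Put $f_x=e^{iq\cdot x}$ in (3), with $q=(2\pi/L,0,\dots,0)$. Take expectations, using translation invariance, and using (18) on the exceptional event. This gives
$$\sigma\sum_x\mathbb E|G_{0x}|^2(1-\cos q\cdot x)=(1+o(1))\,\ell(q)+O\big(|q|^2\eta^{-4}e^{-K}\big).$$
By (18), replacing $1-\cos q\cdot x$ by $|q|^2x_1^2/2$ costs $O(|q|^4\eta^{-6})$. By (16),
$$\ell(q)=(1+o(1))\frac{\langle|\nabla\omega|^2\rangle_E\,|q|^2}{4d\kappa\eta}.$$
Both errors are negligible compared with this. Insert $\sigma=\eta/\mu$ and sum over the $d$ coordinates. ∎

**Proof of Theorem 1.** Fix $k\in\mathbb R^d$, and let $q$ be a point of $(2\pi/L)\mathbb Z^d$ nearest to $\lambda k/\sqrt t$. Let $e_q$ denote the function $e^{iq\cdot x}$ and also multiplication by it. For $u\ge0$ define on the torus
$$V(u)=e^{iutH}e_q\,e^{-iutH},\qquad\Phi(u)=\langle\delta_0,V(u)\delta_0\rangle .$$
Put
$$\Phi_\infty(u)=\int e^{-uD(E)|k|^2}\rho(E)\,dE .$$
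Since $t/L\to0$, $\Phi(1)$ differs by $o(1)$ from the characteristic function at $k$ of the rescaled position on $\mathbb Z^d$. We show that $\Phi(1)\to\Phi_\infty(1)$ in $L^1(\mathbb P)$.

*Step 1: Laplace transforms.* Fix $\alpha>0$ and put $\eta=\alpha/(2t)$. Let $T_{xy}=|G_{xy}(E+i\eta)|^2$. By Plancherel,
$$\int_0^\infty\alpha e^{-\alpha u}\Phi(u)\,du=\frac\eta\pi\int_{\mathbb R}(Te_q)(0)\,dE . \tag{19}$$
For $E\in I$, the Ward identity, (2) and (3) give $\|\sigma T-(1-\ell)\|\le C\varepsilon^{1/2}$ with probability at least $1-e^{-K}$. We always have $\|T\|\le\eta^{-2}$. By translation invariance,
$$\mathbb E\big|\sigma(Te_q)(0)-1+\ell(q)\big|^2=\frac1N\,\mathbb E\big|(\sigma T-1+\ell)e_q\big|^2\longrightarrow0 .$$
Since $\lambda^2t\to\infty$, both $\eta$ and $|q|$ are $o(\lambda^2)$. So (16) gives
$$1-\ell(q)\to\frac{\alpha}{\alpha+D(E)|k|^2},$$
uniformly on $I$. Also $\eta/(\pi\sigma)\to\rho(E)$.

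For $q=0$ both sides of (19) equal $1$. Since $|Te_q|\le Te_0$ pointwise, the energies outside $I$ contribute at most $1-\int_I\rho+o(1)$ to (19) in $L^1(\mathbb P)$. Letting $I$ exhaust $\mathcal E$, we obtain
$$\int_0^\infty g\,\Phi\,du\longrightarrow\int_0^\infty g\,\Phi_\infty\,du\qquad\text{in }L^1(\mathbb P) \tag{20}$$
for $g(u)=e^{-\alpha u}$. These functions span a dense subspace of $L^1(0,\infty)$, and $|\Phi|\le1$. So (20) holds for all $g\in L^1(0,\infty)$.

*Step 2: removing the time average.* Translation invariance and the unitary invariance of the Hilbert–Schmidt norm give
$$\begin{aligned}\mathbb E|\Phi(1+u)-\Phi(1)|^2&\le\frac1N\,\mathbb E\|V(1+u)-V(1)\|_{\rm HS}^2\\&=\frac1N\,\mathbb E\|V(u)-V(0)\|_{\rm HS}^2=2-2\operatorname{Re}\mathbb E\Phi(u).\end{aligned}$$
Average over $u\in[0,\gamma]$ and use (20):
$$\limsup_{\lambda\to0}\ \mathbb E\Big|\Phi(1)-\frac1\gamma\int_1^{1+\gamma}\Phi_\infty\,du\Big|^2\le2-\frac2\gamma\int_0^\gamma\Phi_\infty\,du .$$
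The function $\Phi_\infty$ is continuous and $\Phi_\infty(0)=1$. Letting $\gamma\to0$ gives $\Phi(1)\to\Phi_\infty(1)$.

By Fourier inversion and dominated convergence, the theorem follows for $f\in C_c^\infty(\mathbb R^d)$. The limit is a probability measure, so it extends to all bounded continuous $f$. ∎
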